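# Transgression and bounded cohomology with irreducible unitary coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the continuous bounded cohomology of $\mathrm{SO}_0(d,1)$ in every degree, with coefficients in every non-trivial irreducible unitary representation. It is finite-dimensional, and above degree two it agrees with continuous cohomology. For $\mathrm{SL}_2(\mathbb R)$ it is concentrated in degree two. Every other simple Lie group of rank one has an irreducible unitary representation whose second bounded cohomology is infinite-dimensional. This answers a finiteness question of Monod in the negative.

## 1. Introduction and statement of the results

Bounded cohomology with unitary coefficients carries many of the invariants of rigidity theory [BM1, MS]. It also arises in the study of a cocompact lattice $\Gamma<G$, whose bounded classes induce to $L^2(G/\Gamma)$, a sum of irreducible representations. The ordinary continuous cohomology of an irreducible unitary representation of a semisimple group is finite-dimensional and well understood [BW]. Few of its bounded counterparts are known. Burger and Monod [BM2] studied $\mathrm{SL}_2(\mathbb R)$ in low degrees and showed that the second bounded cohomology of a spherical representation is one-dimensional. Monod [Mo3] proved vanishing below twice the rank, which in rank one stops at degree one. The only non-vanishing example computed in all degrees that we know of is the automorphism group of a regular tree, treated by Zhao [Z].

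We paraphrase two questions from Monod's problem list.

**Questions** (Monod [Mo2]). *Let $V$ be an irreducible unitary representation of a connected semisimple Lie group $G$ with finite center.*

(a) *Is $H^n_{cb}(G;V)$ finite-dimensional for every $n$?*

(b) *For $G=\mathrm{SL}_2(\mathbb R)$, in which degrees can it be non-zero?*

Trivial coefficients are the subject of a separate conjecture, and we assume throughout that $V$ is non-trivial. For $G=\mathrm{SO}_0(d,1)$, let $\ell(V)$ be the least degree of a spherical harmonic on $S^{d-1}$ that occurs in the restriction of $V$ to $\mathrm{SO}(d)$. Put $\ell(V)=\infty$ if there is none. Set
$$
j(V)=\begin{cases}1&\text{if }\ell(V)\text{ is odd, or if }d=2\text{ and }\ell(V)=0,\\0&\text{otherwise.}\end{cases}
$$

**Theorem 1.** *Let $G=\mathrm{SO}_0(d,1)$ with $d\ge2$, and let $V$ be a non-trivial irreducible unitary representation.*

(i) *The comparison map $H^n_{cb}(G;V)\to H^n_c(G;V)$ is an isomorphism for every $n\ge3$.*

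(ii) *Bounded cohomology vanishes in degrees $0$ and $1$, and there is an exact sequence*
$$
0\to H^1_c(G;V)\to\mathbb C^{j(V)}\to H^2_{cb}(G;V)\to H^2_c(G;V)\to0.
$$

*In particular, $H^n_{cb}(G;V)$ is finite-dimensional for all $n$ and vanishes for $n>d$.*

This answers Question (b).

**Corollary.** *Let $V$ be a non-trivial irreducible unitary representation of $G=\mathrm{SL}_2(\mathbb R)$ or $\mathrm{SL}_2(\mathbb C)$. Then $H^n_{cb}(G;V)=0$ for $n\ne2$, and $H^2_{cb}(G;V)$ has dimension at most one. The dimension is one exactly in the following cases.*

- *For $\mathrm{SL}_2(\mathbb R)$: the spherical representations and the discrete series of weights $\pm6,\pm10,\pm14,\dots$*
- *For $\mathrm{SL}_2(\mathbb C)$: the representations whose smallest $\mathrm{SU}(2)$-type has dimension $3,7,11,\dots$*

In general the answer to Question (a) is negative.

**Theorem 2.** *Let $G$ be a connected simple Lie group with finite center and real rank one that is not locally isomorphic to any $\mathrm{SO}(d,1)$. Then $G$ has an irreducible unitary principal series representation $V$ for which $H^2_{cb}(G;V)$ is infinite-dimensional.*

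Thus, in rank one, finiteness holds for all non-trivial $V$ exactly in the real hyperbolic case. We do not compute the higher degrees for the groups in Theorem 2, and we do not treat higher rank.

Our method comes from Ott's work on trivial coefficients for $\mathrm{PSL}_2(\mathbb R)$ [O], which builds on [HO]. There the coboundary operator is combined with an exact complex of differential operators, and the differential equations are solved by integrating along the geodesic flow. All solutions are bounded except at one place, where a $1$-form must be *tame*, meaning that its integrals along geodesics are bounded. Ott verifies tameness for multiples of the Kähler class.

We use the same scheme, but regard the tame objects as a $G$-module $\mathcal T$ and prove that its higher bounded cohomology vanishes. The proof resolves $\mathcal T$ by cochains on aligned tuples, an idea introduced for trees by Bucher and Monod [BuM]. In hyperbolic space these cochains must depend in a Hölder way on the geodesic. Amenability gives primitives that are Hölder in either the stable or the unstable direction, and irreducibility of $V$ allows us to achieve both at once. What survives is a transgression map in degree two. Its classes are analogues of those constructed for surfaces by Barge and Ghys [BG] and Picaud [P].

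Sections 2 and 3 set up the function spaces and their cohomology. Section 4 constructs the differential complex, and Section 5 proves the vanishing theorem for $\mathcal T$. Theorem 1 is proved in Section 6 and Theorem 2 in Section 7.

## 2. Function spaces

### 2.1. The group and the representation

Until Section 7, let $G=\mathrm{SO}_0(d,1)$, and let $X=G/K$ be hyperbolic space with base point $o$. Let $A=\{a_t\}$ translate at unit speed along a geodesic through $o$. Let $M$ be the centralizer of $A$ in $K$, and let $w\in K$ reverse this geodesic. We parametrize the horospherical subgroups $N$ and $\bar N$ by $\mathbb R^{d-1}$ so that
$$
a_tn_ya_{-t}=n_{e^ty},\qquad a_t\bar n_za_{-t}=\bar n_{e^{-t}z}.
$$
The unit tangent bundle $SX=G/M$ carries an invariant Riemannian metric, the geodesic flow $\varphi_t(gM)=ga_tM$, and the flip $\iota(gM)=gwM$.

We fix a non-trivial irreducible unitary representation $V$, with smooth vectors $V^\infty$. Let $L$ be the generator of $A$. Let $\Delta$ and $\bar\Delta$ be the sums of the squares of the standard generators of $N$ and $\bar N$. By the Howe–Moore theorem [HM], $A$ has no eigenvector in $V$ and $N$ has no fixed vector.

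The letter $C$ denotes constants that may change from line to line.

### 2.2. Aligned tuples

A tuple in $(SX)^{m+1}$ is *aligned* if its entries lie on one orbit of the flow, in any order. Such tuples form a space $Y_m$, with the maximum of the distances as metric. We write
$$
[g;t]=(ga_{t_0}M,\dots,ga_{t_m}M),\qquad t_-=\min_it_i,\qquad t_+=\max_it_i.
$$

**Lemma 2.1.** *If $g'=gn_y\bar n_z$, then*
$$
d(ga_sM,g'a_sM)\le C(e^{-s}|y|+e^s|z|).\tag{2.1}
$$
*If $\tau'\in Y_m$ has sufficiently small distance $\epsilon$ from $[g;t]$, then $\tau'=[g';t']$ with $g'$ as above and*
$$
e^{-t_-}|y|\le C\epsilon,\qquad e^{t_+}|z|\le C\epsilon,\qquad|t_i-t_i'|\le C\epsilon.
$$

*Proof.* The identity $g'a_s=ga_sn_{e^{-s}y}\bar n_{e^sz}$ gives (2.1). The map $(y,z,s)\mapsto n_y\bar n_za_sM$ is a diffeomorphism onto an open subset of $G/M$. Applying this at the first entry shows that $\tau'=[g';t']$. The $i$-th entry of $\tau'$, translated by $(ga_{t_i})^{-1}$, then has coordinates $(e^{-t_i}y,e^{t_i}z,t_i'-t_i)$. It lies within $\epsilon$ of the origin, so these coordinates are $O(\epsilon)$. ∎

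In particular, the two flow lines stay $C\epsilon$-close for $s\in[t_--3,t_++3]$.

### 2.3. Forms, cochains and potentials

We call a $V$-valued function *Hölder* if it is bounded and satisfies a uniform Hölder estimate with some exponent $\alpha\in(0,1]$. Let $\delta$ be the homogeneous coboundary operator on tuples. We use the following $G$-modules of $V$-valued functions.

- $\Omega^n$ consists of the smooth $n$-forms on $X$ that are bounded together with each of their covariant derivatives.
- $\mathcal A^m$ consists of the alternating Hölder functions on $Y_m$. We put $\mathcal Z=\ker(\delta\colon\mathcal A^1\to\mathcal A^2)$.
- $\mathcal P$ consists of the *potentials*. These are the functions $F\colon X\times X\to V$ such that $F(x,z)=F(x,y)+F(y,z)$ for collinear $x,y,z$, and whose pullback to $Y_1$ is Hölder on the set $|t_0-t_1|\le1$.
- $\mathcal T\subset\mathcal P$ consists of the *tame* potentials, namely those that are bounded functions.

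A subset of one of these spaces is *bounded* if the defining estimates hold on it with common constants and a common exponent. All estimates below are uniform on bounded sets.

A form $\eta\in\Omega^1$ defines the potential $F_\eta(x,y)=\int_{[x,y]}\eta$.

**Lemma 2.2.** (i) *Every potential satisfies $\|F(x,y)+F(y,z)+F(z,x)\|\le C$ for all $x,y,z\in X$.*

(ii) *The module $\mathcal T$ is the $\iota$-invariant part of $\mathcal Z$, with the same bounded sets. In particular, it is a direct summand of $\mathcal Z$.*

*Proof.* (i) Let $T=\frac12(d(x,y)+d(x,z)-d(y,z))$. Let $y',z'$ be the points at distance $T$ from $x$ on the two sides issuing from $x$. At time $s\le T$, the unit tangent vectors of these sides have distance at most $Ce^{s-T}$. Cutting into unit segments and summing a geometric series gives
$$
\|F(x,y')-F(x,z')\|\le C.
$$
Add the corresponding estimates at the three vertices, using $F(p,q)=-F(q,p)$.

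(ii) An $\iota$-invariant element of $\mathcal Z$ depends only on footpoints, and so is a tame potential. Conversely, let $F\in\mathcal T$. Compare $[g;0,t]$, where $t\ge0$, with a pair at small distance $\epsilon$, using Lemma 2.1. Adjusting the end times costs $C\epsilon^\alpha$. After cutting $[0,t]$ at the integers, the piece at time $s$ costs at most $C\epsilon^\alpha(e^{-s}+e^{s-t})^\alpha$. The sum is at most $C\epsilon^\alpha$, so $F\in\mathcal Z$. ∎

## 3. Cohomology

### 3.1. Resolutions

Let $E$ be $V$, one of the modules above, or a finite sum of them. We give $E$ the topology of pointwise norm convergence. On bounded sets this agrees with locally uniform convergence, including all derivatives in the case of forms. The action of $G$ is jointly continuous on bounded sets.

Let $C^q(E)$ be the space of continuous equivariant maps $G^{q+1}\to E$ with bounded range. We write $\partial$ for the homogeneous coboundary and $H^q_b(E)$ for the cohomology. Thus $H^0_b(E)=E^G$ and $H^q_b(V)=H^q_{cb}(G;V)$.

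A linear map is *admissible* if it preserves bounded sets and is continuous on them. A complex
$$
0\to E\to E^0\to E^1\to\cdots
$$
of equivariant admissible maps is a *resolution* if it is exact and each map has an admissible right inverse on its image. These right inverses need not be equivariant.

**Lemma 3.1.** *If $E^\bullet$ is a resolution of $E$ and $H^q_b(E^i)=0$ for all $i$ and all $q\ge1$, then $H^n_b(E)\cong H^n((E^\bullet)^G)$.*

*Proof.* A right inverse $k$ acts on cochains by
$$
c\longmapsto\big((g_0,\dots,g_q)\mapsto g_0kg_0^{-1}c(g_0,\dots,g_q)\big).
$$
Hence $0\to C^q(E)\to C^q(E^\bullet)$ is exact for each $q$. By assumption, $0\to(E^i)^G\to C^\bullet(E^i)$ is exact for each $i$. Both sides therefore compute the total cohomology of the double complex $C^q(E^i)$. ∎

### 3.2. Cochain contractions

**Lemma 3.2.** *If $E$ is $\Omega^n$, $\mathcal A^m$ or $\mathcal P$, then $H^q_b(E)=0$ for $q\ge1$.*

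*Proof.* Choose $\chi\in C_c^\infty(X)$ whose translates $\chi_g$ satisfy $\int_G\chi_g\,dg=1$. Let $\chi_g$ act on forms by multiplication. Let it act on $\mathcal A^m$ by multiplication with the mean of its values at the $m+1$ footpoints. On potentials, let it act by the Stieltjes integral
$$
(\chi_g\cdot F)(x,y)=\chi_g(y)F(x,y)-\int_0^{d(x,y)}(\chi_g\circ\gamma)'(s)\,F(x,\gamma(s))\,ds,
$$
where $\gamma$ is the geodesic from $x$ to $y$. In each case $\int_G\chi_g\cdot e\,dg=e$. Put
$$
(Ic)(g_1,\dots,g_q)=\int_G\chi_g\cdot c(g,g_1,\dots,g_q)\,dg.
$$
Near a given point, aligned tuple, or pair at distance at most one, only a set of $g$ of uniformly bounded measure contributes. Hence $Ic\in C^{q-1}(E)$, and $\partial I+I\partial=\mathrm{Id}$. ∎

This argument does not apply to $\mathcal T$, because the integral over $g$ need not be tame.

## 4. The tame de Rham complex

The following complex plays the role of the Cauchy–Frobenius complex of [O]:
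$$
\mathcal R^\bullet:\qquad\Omega^0\xrightarrow{D}\Omega^1\oplus\mathcal T\xrightarrow{D}\Omega^2\oplus\mathcal P\xrightarrow{D}\Omega^3\xrightarrow{d}\Omega^4\to\cdots.
$$
Its differentials are
$$
Df=(df,F_{df}),\qquad D(\eta,F)=(d\eta,F_\eta-F),\qquad D(\omega,F)=d\omega.
$$

**Proposition 4.1.** *The complex $\mathcal R^\bullet$ is a resolution of $V$.*

*Proof.* **Step 1.** The kernel in degree zero consists of the constants, and $f\mapsto f(o)$ is the required inverse. If $D(\eta,F)=0$, then $\eta$ is closed and $F_\eta=F$ is tame. So $f(x)=F(o,x)$ lies in $\Omega^0$, and $Df=(\eta,F)$.

**Step 2.** We solve $d\eta=\omega$ for a closed form $\omega\in\Omega^n$ with $n\ge2$.

Use upper half-space coordinates $(z,y)$, the vector field $Z=y\partial_y$, and its flow $\psi_t(z,y)=(z,e^ty)$. Write the contraction of $\omega$ with $Z$ as $i_Z\omega=\sum_If_I\,dz^I/y^{n-1}$, and put
$$
S\omega=-\int_0^\infty\psi_t^*i_Z\omega\,dt=-\sum_I\Big(\int_0^\infty e^{-(n-1)t}f_I(z,e^ty)\,dt\Big)\frac{dz^I}{y^{n-1}}.
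$$
The iterated derivatives of $f_I\circ\psi_t$ along the orthonormal frame $y\partial_{z_i},y\partial_y$ are bounded uniformly in $t\ge0$. This frame has constant Christoffel symbols, so $S$ is admissible. Since $\psi_t^*\omega\to0$, Cartan's formula gives $dS\omega=\omega$. This proves the claim in degrees at least three.

**Step 3.** Let $(\omega,F)\in\mathcal R^2$ with $d\omega=0$, and put $F_1=F-F_{S\omega}$.

Let $f$ be the convolution of $x\mapsto F_1(o,x)$ with a smooth, compactly supported, radial probability kernel. By Lemma 2.2(i), the function $F_1(o,\cdot)$ has uniformly bounded oscillation on balls of a fixed radius. Hence $df\in\Omega^1$, and $f-F_1(o,\cdot)$ is bounded. Applying Lemma 2.2(i) again shows that $F_{df}-F_1$ is tame. Then
$$
D(S\omega+df,\;F_{df}-F_1)=(\omega,F),
$$
and this preimage depends admissibly on $(\omega,F)$. ∎

## 5. The cohomology of tame potentials

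### 5.1. Outgoing vectors

Realize $X$ as a hyperboloid in Minkowski space, with bilinear form $(\cdot,\cdot)$. A unit tangent vector $\mathbf v=(x,v)$ is determined by the null vectors $\xi^\pm=x\pm v$, and $\varphi_t$ multiplies these by $e^{\pm t}$. Define functions $h$ and $\theta$ on $SX$ by
$$
e^h=-(o,\xi^+),\qquad e^{h-2\theta}=-(o,\xi^-).
$$
Both increase at unit speed along the flow. The function $\theta$ vanishes at the point of each geodesic nearest to $o$.

Let $U=\{\theta\ge0\}$. Let $\mathbf o(\mathbf v)$ be the unit vector at $o$ with the same forward endpoint as $\mathbf v$, and put $\hat{\mathbf v}=\varphi_{h(\mathbf v)}\mathbf o(\mathbf v)$. The map $\mathbf v\mapsto\hat{\mathbf v}$ commutes with the flow.

**Lemma 5.1.** *The function $\tanh\theta$ is Lipschitz on $SX$. On $U$ we have $h\ge0$ and*
$$
d(\mathbf v,\hat{\mathbf v})\le Ce^{-\theta(\mathbf v)},
$$
*and the maps $h$, $\mathbf o$ and $\mathbf v\mapsto\hat{\mathbf v}$ satisfy uniform Lipschitz estimates at small distances.*

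*Proof.* Let $|\cdot|_x$ be the Euclidean norm on Minkowski space associated with $x\in X$. Then
$$
|\cdot|_o\le e^{d(o,x)}|\cdot|_x,\qquad|o|_x\le e^{d(o,x)}\le2|(o,x)|.
$$
Moving $\mathbf v$ by a small distance $\epsilon$ changes $x$, $v$ and $\xi^\pm$ by $O(\epsilon)$ in the norm $|\cdot|_x$. The first claim follows from $\tanh\theta=(o,v)/(o,x)$.

On $U$ we have $e^h\ge\cosh d(o,x)$. Hence $h\ge0$ and $|o|_x\le e^{d(o,x)}\le2e^h$, so $h$ changes by $O(\epsilon)$. The null vectors of $\hat{\mathbf v}$ are
$$
\xi^+\qquad\text{and}\qquad2e^{-h}o-e^{-2h}\xi^+.
$$
In the norm $|\cdot|_x$ they are bounded and change by $O(\epsilon)$. The forward null vector of $\mathbf o(\mathbf v)$ is $e^{-h}\xi^+$. It changes by $O(\epsilon e^{-h})$ in $|\cdot|_x$, and hence by $O(\epsilon)$ in $|\cdot|_o$.

Finally, $\mathbf v=gM$ and $\hat{\mathbf v}$ have the same $\xi^+$, so $\hat{\mathbf v}=gn_yM$ for some $y$. We have just seen that $|y|$ is bounded when $\theta=0$. Along the flow it is multiplied by $e^{-t}$. ∎

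### 5.2. The aligned resolution

**Proposition 5.2.** *The complex $0\to\mathcal Z\to\mathcal A^1\to\mathcal A^2\to\cdots$ is a resolution.*

*Proof.* Let $b\in\mathcal A^m$ be a cocycle with $m\ge2$. We construct a primitive whose values are fixed finite linear combinations of values of $b$, with uniform Hölder estimates. This gives an admissible right inverse.

Let $Y^+$ be the set of aligned tuples on which $\theta\ge0$, and $Y^-$ the set on which $\theta\le0$. For a tuple $\tau$, let $h_-,h_+$ be the minimum and maximum of $h$ on its entries, and $\theta_-$ the minimum of $\theta$.

**Step 1.** We reduce to an exponentially decaying cocycle on $Y^+$.

Put $\beta_1(\tau)=b(\mathbf o,\hat\tau)$, where $\mathbf o$ is the common value of $\mathbf o(\mathbf v)$ on the entries of $\tau$. By Lemma 5.1 this function is Hölder on $Y^+$. The cocycle identity gives $\delta\beta_1(\tau)=b(\hat\tau)$. Hence $b'=b-\delta\beta_1$ is an alternating Hölder cocycle on $Y^+$ with
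$$
\|b'(\tau)\|\le Ce^{-\alpha\theta_-}.\tag{5.1}
$$

**Step 2.** We construct a primitive of $b'$ on $Y^+$.

For an integer $k\ge0$, let $\rho_k$ move $\mathbf v$ forward for time $\max(0,k-h(\mathbf v))$. Define
$$
P_k(\mathbf v_0,\dots,\mathbf v_{m-1})=\sum_i(-1)^ib'(\rho_k\mathbf v_0,\dots,\rho_k\mathbf v_i,\rho_{k+1}\mathbf v_i,\dots,\rho_{k+1}\mathbf v_{m-1}).
$$
The prism identity gives $\delta P_k=\rho_{k+1}^*b'-\rho_k^*b'$. Here $\rho_0$ is the identity on $U$, and $\rho_k$ collapses any given tuple to a point for large $k$.

Since $b'$ is alternating and has at least three arguments, $P_k(\tau)=0$ unless $h_--1<k<h_+$. Thus $\beta_2=-\sum_kP_k$ is a finite sum at each tuple, and $\delta\beta_2=b'$.

By (5.1), $\|P_k(\tau)\|\le Ce^{-\alpha(k-h_-)}$, so $\beta_2$ is bounded. Let $\tau,\tau'\in Y^+$ have small distance $\epsilon$. By Lemmas 2.1 and 5.1, the tuples $\rho_k\tau$ and $\rho_k\tau'$ are $C\epsilon$-close for $k\le h_++2$. For every $k$ that contributes, we therefore have
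$$
\|P_k(\tau)-P_k(\tau')\|\le C\min(\epsilon^\alpha,e^{-\alpha(k-h_-)})\le C\epsilon^{\alpha/2}e^{-\alpha(k-h_-)/2}.
$$
Summing shows that $\beta_2$ is Hölder.

The alternation $\beta^+$ of $\beta_1+\beta_2$ is now a Hölder primitive of $b$ on $Y^+$. Applying the flip gives such a primitive $\beta^-$ on $Y^-$.

**Step 3.** We glue the two primitives.

On each flow line, let $\mathbf p$ be the vector with $\theta=0$. Let $r^\pm$ be the nearest-point retraction of the line onto its half $\{\pm\theta\ge0\}$. Put
$$
\beta(\tau)=b(\mathbf p,\tau)-b(\mathbf p,r^+\tau)-b(\mathbf p,r^-\tau)+\beta^+(r^+\tau)+\beta^-(r^-\tau).
$$
This function is bounded and alternating, and $\delta\beta=b$. Because $m\ge2$, it equals $\beta^\pm$ on $Y^\pm$.

It remains to compare two tuples $[g;t]$ and $[g';t']$ at small distance $\epsilon$, written as in Lemma 2.1, that do not both lie in $Y^+$ or both in $Y^-$. Either $\theta$ changes sign on the first tuple, or some pair of corresponding entries is separated by $\{\theta=0\}$. Since $\tanh\theta$ is Lipschitz, there is $s\in[t_-,t_+]$ with
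$$
|\theta(ga_sM)|\le C\epsilon,\qquad|\theta(g'a_sM)|\le C\epsilon.
$$
So the two vectors $\mathbf p$ are $C\epsilon$-close, and the same holds for the retracted tuples. Each of the five terms in $\beta$ then satisfies a Hölder estimate. ∎

### 5.3. A splitting operator

We now use irreducibility. Write $\ell=\ell(V)$, and note that $V^M\ne0$ exactly when $\ell<\infty$.

**Lemma 5.3.** *Suppose that $V^M\ne0$. Let $\mathbb I=\mathbb Z$ if $(d,\ell)=(2,0)$, and $\mathbb I=\{\ell,\ell+1,\dots\}$ otherwise.*

(i) *The $K$-finite vectors in $V^M$ have an orthonormal basis $(e_k)_{k\in\mathbb I}$ with*
$$
we_k=(-1)^ke_k,\qquad Le_k=c_ke_{k+1}-\bar c_{k-1}e_{k-1},
$$
*where all $c_k$ with $k\in\mathbb I$ are non-zero and terms indexed outside $\mathbb I$ are omitted.*

(ii) *There is a polynomial $p$ with $\bar\Delta\Delta=p(L)$ on $(V^\infty)^M$.*

*Proof.* For $d=2$, part (i) is the standard description of the representations of $\mathrm{PSL}_2(\mathbb R)$ [Kn]. The Casimir operator is a scalar, so the product of the generators of $\bar N$ and $N$ is a polynomial in $L$. Their commutation relations with $L$ then give (ii).

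Let $d\ge3$. The $K$-types of $V$ have multiplicity one, by the subquotient theorem and the branching rule from $\mathrm{SO}(d)$ to $\mathrm{SO}(d-1)$. The $K$-types with an $M$-fixed vector are the spaces $\mathcal H_k$ of spherical harmonics. Their $M$-fixed vector $e_k$ is the zonal harmonic, which has parity $(-1)^k$ under $w$.

The tensor product $\mathbb C^d\otimes\mathcal H_k$ contains $\mathcal H_{k'}$ only if $|k-k'|\le1$. Since $L$ is skew and anticommutes with $w$, it acts as stated. If some $k\ge\ell$ were missing, or some $c_k$ vanished, then $L$ would preserve a non-zero finite-dimensional space. This is impossible because $A$ has no eigenvector.

It follows that the span of the $e_k$ is $\mathbb C[L]e_\ell$. The operator $\bar\Delta\Delta$ preserves this span and commutes with $L$, so it is a polynomial in $L$ there. The span is dense in $(V^\infty)^M$. ∎

Define $R=(1-\Delta)^{-1}$ by the spectral theorem for $N$. It preserves $V^M$. The operators
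$$
R_s=a_sRa_{-s}=(1-e^{2s}\Delta)^{-1}
$$
depend smoothly on $s$ in operator norm, with bounded derivatives.

**Lemma 5.4.** *For every $v\in V$ we have $\|(n_y-1)Rv\|\le|y|\,\|v\|$. If $v\in V^M$ and $s\mapsto a_sv$ is Hölder with exponent $\alpha$, then*
$$
\|(\bar n_z-1)(1-R)v\|\le C|z|^{\alpha'}.
$$
*Here $\alpha'>0$ depends only on $\alpha$ and $V$, and $C$ is uniform for $v$ with common Hölder bounds.*

*Proof.* The first estimate follows from the spectral theorem. For the second, let $k=\deg p$.

First take $v\in(V^\infty)^M$. The operator $R$ is convolution over $N$ with an integrable, exponentially decaying kernel, and $\operatorname{Ad}(n_y)$ grows polynomially. Hence $Rv\in(V^\infty)^M$. Lemma 5.3 gives
$$
\bar\Delta(1-R)v=-\bar\Delta\Delta Rv=-p(L)Rv.
$$
Differentiating $a_sRv=R_sa_sv$ bounds the right side by $C\sum_{i\le k}\|L^iv\|$. The spectral theorem for $\bar N$ now yields
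$$
\|(\bar n_z-1)(1-R)v\|\le C|z|\sum_{i\le k}\|L^iv\|.\tag{5.2}
$$

For general $v$, let $v_\epsilon$ be its mollification along $A$ at scale $\epsilon\le1$. Approximating $v$ by smooth $M$-fixed vectors shows that (5.2) holds for $v_\epsilon$. Since $\|v-v_\epsilon\|\le C\epsilon^\alpha$, we obtain the bound $C(\epsilon^\alpha+|z|\epsilon^{-k})$. For $|z|\le1$, choose $\epsilon=|z|^{1/(k+\alpha)}$. For $|z|>1$ the claim is trivial. ∎

### 5.4. Vanishing

**Proposition 5.5.** *We have $H^q_b(\mathcal T)=0$ for all $q\ge1$.*

*Proof.* By Lemma 2.2(ii) it is enough to treat $\mathcal Z$. Proposition 5.2 and Lemmas 3.1 and 3.2 give
$$
H^q_b(\mathcal Z)\cong H^{q+1}((\mathcal A^\bullet)^G)\qquad(q\ge1).
$$

**Step 1.** We describe the invariant aligned cochains.

Let $\mathcal B^m$ be the space of alternating Hölder maps $b\colon\mathbb R^{m+1}\to V^M$ that satisfy
$$
b(t_0+s,\dots,t_m+s)=a_sb(t).
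$$
Define subspaces $\mathcal B^m_+$ and $\mathcal B^m_-$ by requiring, for some $\alpha>0$, the respective estimates
$$
\|(n_y-1)b(t)\|\le C(e^{-t_-}|y|)^\alpha,\qquad\|(\bar n_z-1)b(t)\|\le C(e^{t_+}|z|)^\alpha.
$$
Both are subcomplexes, because deleting an entry can only increase $t_-$ and decrease $t_+$. By Lemma 2.1, the assignment $[g;t]\mapsto g\,b(t)$ identifies $\mathcal B_+\cap\mathcal B_-$ with $(\mathcal A^\bullet)^G$.

**Step 2.** The complexes $\mathcal B$, $\mathcal B_+$ and $\mathcal B_-$ have no cohomology in positive degrees.

Apply a translation-invariant mean concentrated at $+\infty$, in the weak sense, to $s\mapsto b(s,t)$. This contracts $\mathcal B$. It preserves $\mathcal B_+$, since inserting a large $s$ does not change $t_-$. A mean concentrated at $-\infty$ does the same for $\mathcal B_-$.

**Step 3.** We have $\mathcal B=\mathcal B_++\mathcal B_-$.

Let $s(t)$ be the arithmetic mean of the entries of $t$, and put
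$$
b_+(t)=R_{s(t)}b(t),\qquad b_-(t)=(1-R_{s(t)})b(t).
$$
Both belong to $\mathcal B$. Apply Lemma 5.4 to the vectors $a_{-s(t)}b(t)$, which are uniformly Hölder along $A$. We obtain
$$
\|(n_y-1)b_+(t)\|\le Ce^{-s(t)}|y|,\qquad\|(\bar n_z-1)b_-(t)\|\le C(e^{s(t)}|z|)^{\alpha'}.
$$
Since $t_-\le s(t)\le t_+$, this gives $b_\pm\in\mathcal B_\pm$.

**Step 4.** The sequence
$$
0\to\mathcal B_+\cap\mathcal B_-\to\mathcal B_+\oplus\mathcal B_-\to\mathcal B\to0
$$
is therefore exact. By Step 2, its first term has no cohomology in degrees at least two. ∎

## 6. Transgression

### 6.1. The exact sequence

Proposition 5.5 and Lemma 3.2 show that every term of $\mathcal R^\bullet$ satisfies the hypothesis of Lemma 3.1. Hence
$$
H^n_{cb}(G;V)\cong H^n((\mathcal R^\bullet)^G).
$$

By van Est's theorem, the complex $(\Omega^\bullet)^G=\operatorname{Hom}_K(\bigwedge^\bullet T_oX,V^\infty)$ computes $H^\bullet_c(G;V)$ [BW]. This complex is finite-dimensional. The projection $\mathcal R^\bullet\to\Omega^\bullet$ maps the double complex of Lemma 3.1 to van Est's double complex of continuous cochains with values in smooth forms. It extends the identity of $V$, so it induces the comparison map.

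On invariants this projection is surjective. Its kernel is the complex $\mathcal T^G\hookrightarrow\mathcal P^G$, placed in degrees $1$ and $2$. Put $J=\mathcal P^G/\mathcal T^G$. Bounded $1$-cocycles in a Hilbert space are coboundaries, so $H^1_{cb}(G;V)=0$. The long exact sequence now gives the following.

**Proposition 6.1.** *The comparison map is an isomorphism in degrees at least three, and there is an exact sequence*
$$
0\to H^1_c(G;V)\to J\to H^2_{cb}(G;V)\to H^2_c(G;V)\to0.
$$

### 6.2. Invariant potentials

Let $W$ be the space of $u\in V^M$ for which $gM\mapsto gu$ is Hölder on $SX$. Let $W^\pm$ be the eigenspaces of $w$. Each $u\in W^-$ defines an invariant potential
$$
F^u(go,ga_to)=g\int_0^ta_su\,ds.\tag{6.1}
$$
The condition $wu=-u$ makes this independent of the orientation of the geodesic.

The next computation uses a three-term recurrence familiar from the study of invariant distributions for geodesic flows, as in [R].

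**Proposition 6.2.** *We have $\dim J=j(V)$.*

*Proof.* **Step 1.** Every class in $J$ has the form (6.1).

Given $F\in\mathcal P^G$, put $u=F(a_{-1/2}o,a_{1/2}o)\in W^-$. By additivity,
$$
F^u(o,a_to)=\int_{-1/2}^{1/2}F(a_so,a_{s+t}o)\,ds=F(o,a_to)+O(1).
$$
In particular, $J=0$ if $V^M=0$. We assume from now on that $V^M\ne0$.

**Step 2.** We characterize tameness.

There are $c>0$ and a Sobolev norm $\|\cdot\|_r$ such that
$$
|\langle a_tv,v'\rangle|\le Ce^{-c|t|}\|v\|_r\|v'\|_r
$$
for smooth vectors [KS, §3]. Mollification extends exponential decay to vectors in $W$, uniformly for common Hölder bounds. So
$$
\Sigma(u,u')=\int_{\mathbb R}\langle a_tu,u'\rangle\,dt
$$
is a $w$-invariant Hermitian form on $W$, and for $t\ge0$
$$
\Big\|\int_0^ta_su\,ds\Big\|^2=t\,\Sigma(u,u)+O(1).
$$
Thus $\Sigma$ is positive semidefinite, and $\dim J$ is its rank on $W^-$.

**Step 3.** We bound the rank from above.

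For $u\in W$, put $x_k=\Sigma(e_k,u)$. Since $\Sigma(Le_k,u)=0$, we have
$$
c_kx_{k+1}=\bar c_{k-1}x_{k-1}.
$$
Suppose that all $x_k$ vanish. Average $u$ against a non-negative, central, $K$-finite approximate identity on $K$. This gives vectors $u_i$ in the span of the $e_k$ that converge to $u$ and have common Hölder bounds. By dominated convergence, $\Sigma(u,u)=\lim\Sigma(u_i,u)=0$.

Hence $W$ modulo the radical of $\Sigma$ embeds antilinearly into the solution space of the recurrence. Vectors in $W^-$ give solutions supported on odd $k$, and vectors in $W^+$ give solutions supported on even $k$.

If $\mathbb I$ is a half-line, the solution space is one-dimensional and supported on $k\equiv\ell\pmod2$. If $\mathbb I=\mathbb Z$, there is one solution of each parity. It remains to show that $\Sigma$ has rank at least one in the first case and at least two in the second.

**Step 4.** Let $E\subset V^M$ be a non-zero closed subspace invariant under $A$ and under the bounded functions of $\Delta$. We find $u\in E\cap W$ with $\Sigma(u,u)>0$.

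The operator $\Delta$ has trivial kernel, and $Q=\frac12\log(-\Delta)$ satisfies $a_sQa_{-s}=Q+s$. By the Stone–von Neumann theorem, $E\cong L^2(\mathbb R;\mathcal K)$ for a Hilbert space $\mathcal K$, with $Q$ acting as the coordinate and $A$ by translations.

Take $u=\phi\otimes e$, where $e$ is a unit vector and $\phi\in C_c^\infty(\mathbb R)$ has integral one. This vector is smooth along $A$ and $N$. Moreover,
$$
u=(1-R)(1+e^{-2Q})u,
$$
and $(1+e^{-2Q})u$ is smooth along $A$. By Lemma 5.4, $u$ is Hölder along $\bar N$. Hence $u\in W$, and $\Sigma(u,u)=1$.

**Step 5.** Taking $E=V^M$ settles the half-line case.

If $\mathbb I=\mathbb Z$, then $d=2$. Let $L_N$ be the generator of $N$. The operator $-iL_N$ is not semidefinite. Otherwise $-i(L_N+wL_Nw^{-1})$ would be semidefinite too, whereas $L_N+wL_Nw^{-1}$ generates $K$ and all weights occur.

Apply Step 4 to the positive and negative spectral subspaces of $-iL_N$. They are orthogonal and $A$-invariant, so the two resulting vectors are orthogonal for $\Sigma$. ∎

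### 6.3. Proof of Theorem 1 and the Corollary

Theorem 1 follows from Propositions 6.1 and 6.2.

For the Corollary, dividing by the finite center $Z$ gives $H^n_{cb}(G;V)\cong H^n_{cb}(G/Z;V^Z)$ [Mo1]. We may therefore apply Theorem 1 with $d=2$ or $3$. The non-trivial representations with non-zero continuous cohomology are the following [BW, Ch. VI].

- For $d=2$, they are the discrete series of weights $\pm2$. Their cohomology is one-dimensional and lies in degree one.
- For $d=3$, there is a single one. It has one-dimensional cohomology in each of the degrees one and two, and no other cohomology.

All of these have $\ell=1$. In general, the discrete series of weights $\pm2k$ have $\ell=k$, and for $d=3$ the smallest $K$-type has dimension $2\ell+1$. The assertions follow. ∎

## 7. The other groups of rank one

Let $G$ be as in Theorem 2. We may assume that its center is trivial. Scale its symmetric space $X$ to have curvature at most $-1$. The definitions of potentials and of $W^-$, formula (6.1), and Lemma 2.2(i) carry over unchanged.

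### 7.1. The transgression map

For $u\in W^-$, Lemma 2.2(i) shows that
$$
(g_0,g_1,g_2)\longmapsto F^u(g_0o,g_1o)+F^u(g_1o,g_2o)+F^u(g_2o,g_0o)
$$
is a bounded continuous cocycle. Its class defines a linear map
$$
\Lambda\colon W^-\to H^2_{cb}(G;V).
$$
Let $W^-_0$ be the space of those $u$ for which $F^u$ is tame.

**Lemma 7.1.** *If $V$ is irreducible and $W^-/W_0^-$ is infinite-dimensional, then so is $H^2_{cb}(G;V)$.*

*Proof.* If $\Lambda u=0$, then $F^u$, viewed on $G^2$, is the sum of a bounded cochain and a continuous $1$-cocycle. The class of this cocycle is well defined, because bounded $1$-cocycles are coboundaries. If the class vanishes, then $F^u$ is bounded. Hence $\ker\Lambda/W_0^-$ embeds into the finite-dimensional space $H^1_c(G;V)$. ∎

### 7.2. Proof of Theorem 2

Let $H$ be the normalizer of $A$, and let $\varepsilon\colon H\to\{\pm1\}$ be the character with kernel $MA$. Let $B^\circ$ be the boundary of $X$ with the two fixed points of $A$ removed. The group $H$ acts properly on $B^\circ$, as one sees by projecting to the axis of $A$.

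**Step 1.** There are uncountably many $H$-orbits in $B^\circ$.

As an $MA$-space, $B^\circ$ is $N\setminus\{1\}$. By the assumption on $G$, the Lie algebra of $N$ is a sum of two non-zero root spaces, with roots $\lambda$ and $2\lambda$. If $Y_1$ and $Y_2$ denote the two components, the ratio $|Y_1|^2/|Y_2|$ is $MA$-invariant and takes all positive values. Each $H$-orbit is a union of at most two $MA$-orbits.

**Step 2.** We choose the representation.

Fix a real number $\nu\ne0$. For an irreducible representation $\mu$ of $M$, let $V_\mu$ be the representation unitarily induced from $\mu\otimes e^{i\nu}$ on $MAN$. It is irreducible by Bruhat's theorem [Kn, Ch. VII]. It consists of the square-integrable sections of a homogeneous bundle $\mathcal E_\mu$ over the boundary.

The stabilizer $H_\xi$ of a point $\xi\in B^\circ$ is a compact subgroup of a conjugate of $MAN$. It is therefore conjugate into $M$, and under this conjugation it acts on the fiber at $\xi$ through $\mu$. By Frobenius reciprocity, there is a $\mu$ for which this fiber contains a non-zero vector transforming by $\varepsilon|_{H_\xi}$.

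There are only countably many $\mu$. By Step 1, one of them works for points $\xi_1,\xi_2,\dots$ in infinitely many distinct orbits. Put $V=V_\mu$.

**Step 3.** We construct potentials.

For a smooth section $f$ with compact support in $B^\circ$, put
$$
u=\int_{H\cap K}\varepsilon(k)\,kf\,dk\in W^-,\qquad\bar u=\int_{\mathbb R}a_tu\,dt=\int_H\varepsilon(h)\,hf\,dh.
$$
By properness, $\bar u$ is a smooth section over $B^\circ$.

If $F^u$ is tame, the sections $\int_{-T}^Ta_tu\,dt$ are bounded in $V$. By Fatou's lemma, $\bar u$ is then an $A$-invariant vector of $V$, and so it is zero. It therefore suffices to show that the sections $\bar u$ span an infinite-dimensional space.

**Step 4.** Fix $r\ge1$. For $i\le r$, let $s_i$ be a local section whose value at $\xi_i$ is a non-zero vector as in Step 2. Put $f_i=\chi_is_i$, where $\chi_i\ge0$ is a bump function with $\chi_i(\xi_i)>0$.

The $H$-orbits are closed. If the supports are small, then $\bar u_i(\xi_k)=0$ for all $k\le r$ with $k\ne i$. On the other hand,
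$$
\bar u_i(\xi_i)=\int_H\chi_i(h^{-1}\xi_i)\,\varepsilon(h)\,h\,s_i(h^{-1}\xi_i)\,dh.
$$
As the support of $\chi_i$ shrinks, properness confines the contributing $h$ to an arbitrarily small neighborhood of $H_{\xi_i}$. There $\varepsilon(h)\,h\,s_i(h^{-1}\xi_i)$ is uniformly close to $s_i(\xi_i)$, so the integral is non-zero.

Thus $\bar u_1,\dots,\bar u_r$ are linearly independent. Since $r$ was arbitrary, Lemma 7.1 completes the proof. ∎

## References

[BG] J. Barge and É. Ghys, *Surfaces et cohomologie bornée*, Invent. Math. 92 (1988).

[BW] A. Borel and N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., Amer. Math. Soc., 2000.

[BuM] M. Bucher and N. Monod, *The bounded cohomology of $\mathrm{SL}_2$ over local fields and $S$-integers*, arXiv:1609.05013.

[BM1] M. Burger and N. Monod, *Continuous bounded cohomology and applications to rigidity theory*, Geom. Funct. Anal. 12 (2002).

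[BM2] M. Burger and N. Monod, *On and around the bounded cohomology of $\mathrm{SL}_2$*, in Rigidity in Dynamics and Geometry, Springer, 2002.

[HO] T. Hartnick and A. Ott, *Bounded cohomology via partial differential equations, I*, Geom. Topol. 19 (2015).

[HM] R. Howe and C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. 32 (1979).

[KS] A. Katok and R. Spatzier, *First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity*, Publ. Math. IHÉS 79 (1994).

[Kn] A. Knapp, *Representation theory of semisimple groups*, Princeton Univ. Press, 1986.

[Mo1] N. Monod, *Continuous bounded cohomology of locally compact groups*, Lecture Notes in Math. 1758, Springer, 2001.

[Mo2] N. Monod, *An invitation to bounded cohomology*, Proc. ICM 2006, Vol. II.

[Mo3] N. Monod, *On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products*, J. Reine Angew. Math. 640 (2010).

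[MS] N. Monod and Y. Shalom, *Orbit equivalence rigidity and bounded cohomology*, Ann. of Math. 164 (2006).

[O] A. Ott, *Transgression in bounded cohomology and a conjecture of Monod*, arXiv preprint, 2018.

[P] J.-C. Picaud, *Cohomologie bornée des surfaces et courants géodésiques*, Bull. Soc. Math. France 125 (1997).

[R] F. Ramírez, *Invariant distributions and cohomology for geodesic flows and higher cohomology of higher-rank Anosov actions*, J. Funct. Anal. 265 (2013).

[Z] C. Zhao, *Bounded cohomology and unitary representations of automorphism groups of regular trees*, arXiv:2507.10141.
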